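\documentclass[12pt]{amsart}
\usepackage{amsmath, amsthm, amssymb}
\usepackage[top=1.25in, bottom=1.25in, left=1.0in, right=1.0in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{KonigTheorem}{K\H{o}nig's Theorem}
\newtheorem*{VizingTheorem}{Vizing's Theorem}
\newtheorem*{MainTheorem}{Main Theorem}

\theoremstyle{definition}
\newtheorem{defn}{Definition}

\theoremstyle{remark}
\newtheorem*{observation}{Observation}
\newtheorem*{claim}{Claim}

\newcommand{\card}[1]{\left|#1\right|}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\ceil}[1]{\left\lceil#1\right\rceil}
\newcommand{\floor}[1]{\left\lfloor#1\right\rfloor}
\newcommand{\ip}[2]{\left\langle#1,#2\right\rangle}
\newcommand{\one}{\mathbf{1}}

\title{The theorems of K\H{o}nig and Vizing for uniform hypergraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

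\begin{document}
\begin{abstract}
We prove that for $r \geq 4$, every $r$-partite $r$-uniform hypergraph with maximum degree $D$ has chromatic index at most $(r-1)D$, and every $r$-uniform hypergraph with maximum degree $D$ and maximum codegree $\mu$ has chromatic index at most $(r-1)D + \mu$. Repeated edges are allowed, and no parameter is assumed to be large. Both bounds are attained for infinitely many $D$ whenever $r-1$ is a prime power. The second extends the Berge--F\"uredi bound for these uniformities from linear hypergraphs to arbitrary codegree.
\end{abstract}
\maketitle

\section{Introduction}
The theorems of K\H{o}nig \cite{Konig} and Vizing \cite{Vizing} bound the chromatic index $\chi'$ of a loopless multigraph using its maximum degree $D$ and its maximum edge multiplicity $\mu$.

\begin{KonigTheorem}
Every bipartite multigraph satisfies $\chi' \leq D$.
\end{KonigTheorem}

\begin{VizingTheorem}
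Every multigraph satisfies $\chi' \leq D + \mu$.
\end{VizingTheorem}

We consider the same two problems for $r$-uniform hypergraphs. Our hypergraphs are finite and may have repeated edges. The chromatic index is the least number of matchings that cover the edges, and $\mu$ is the maximum \emph{codegree}, the largest number of edges containing two given vertices. A hypergraph is \emph{$r$-partite} if its vertices can be split into $r$ \emph{sides} so that each edge has exactly one vertex in each side. Greedy coloring gives $\chi' \leq r(D-1) + 1$. For fixed $r$ and $\mu = o(D)$, the theorem of Pippenger and Spencer \cite{PS} gives $\chi' = (1 + o(1))D$. In general, however, projective planes show that $r$-partite hypergraphs can need $(r-1)D$ colors, and that arbitrary ones can need $(r-1)D + \mu$.

In the $r$-partite case, the matching upper bound is known for two relaxations. A theorem of F\"uredi \cite{FurediMatching} implies that at most $(r-1)D$ edges can be pairwise intersecting, and its weighted version, due to Chan and Lau \cite{ChanLau}, implies that the fractional chromatic index is at most $(r-1)D$. For $\chi'$ itself, Murff and Arsiwalla \cite{MA} recently proved that all graphs satisfy $\chi \leq \ceil{\frac34(\Delta + 1) + \frac14\omega}$. Applied to the line graph, this gives $\chi' \leq (r - \frac14)D$.

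In the general case, Berge \cite{Berge} and F\"uredi \cite{FurediIndex} conjectured an extension of Vizing's Theorem to linear hypergraphs, those with $\mu = 1$. For $r$-uniform hypergraphs it reads $\chi' \leq (r-1)D + 1$, and this was proved for $r \geq 4$ in \cite{MA}. We settle both problems for every $r \geq 4$, with no restriction on $D$ or $\mu$.

\begin{MainTheorem}
Let $r \geq 4$ and let $H$ be an $r$-uniform hypergraph with maximum degree $D$ and maximum codegree $\mu$.
\begin{enumerate}
\item[(a)] If $H$ is $r$-partite, then $\chi'(H) \leq (r-1)D$.
\item[(b)] In every case, $\chi'(H) \leq (r-1)D + \mu$.
\end{enumerate}
\end{MainTheorem}

Part (b) bears on a problem of Erd\H{o}s, who asked for a version of the Erd\H{o}s--Faber--Lov\'asz conjecture with codegree $\mu$. Kang, Kelly, K\"uhn, Methuku and Osthus \cite{KKKMO} proved that $\chi' \leq \mu n$ for hypergraphs on $n$ vertices with $n$ large and $D \leq (1 - o(1))\mu n$. For uniform hypergraphs we get this for every $n$.

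\begin{cor}\label{Designs}
For $r \geq 4$, every $r$-uniform hypergraph on $n$ vertices satisfies $\chi' \leq \mu n$. In particular, the blocks of any $2$-$(n, r, \lambda)$ design split into at most $\lambda n$ partial parallel classes.
\end{cor}
\begin{proof}
Adding up the codegrees of the pairs that contain a vertex of maximum degree gives $(r-1)D \leq \mu(n-1)$. Now apply part (b).
\end{proof}

The Main Theorem follows from a criterion for coloring graphs, proved in Section \ref{SecColoring}, and two inequalities for intersecting families, proved in Section \ref{SecBounds}. We do not settle the case $r = 3$, or the Berge--F\"uredi conjecture for edges of unequal sizes. Section \ref{SecConstructions} gives the extremal examples and shows where the argument breaks down for $r = 3$.

\section{Passing to the line graph}

\begin{defn}
Fix an integer $k \geq 2$. The \emph{slack} of a vertex $v$ of a graph is
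\[s(v) = 3k - 2(d(v) + 1).\]
If all slacks are positive, the \emph{weight} of $v$ is $p(v) = 1/s(v)$, and the weight of a set $X$ of vertices is $p(X) = \sum_{v \in X} p(v)$.
\end{defn}

\begin{thm}\label{Criterion}
If every vertex of a graph $G$ has positive slack and every clique of $G$ has weight at most $1$, then $\chi(G) \leq k$.
\end{thm}

The closest earlier result is \cite[Corollary 5.3]{MA}. It uses almost the same weights, but requires a bound on the weight of blown-up odd cycles as well as cliques. The point of Theorem \ref{Criterion} is that the cliques are enough.

We will take $G$ to be the line graph of $H$, so that $\chi(G) = \chi'(H)$ and the cliques of $G$ are the families of pairwise intersecting edges.

\begin{defn}
The \emph{overlap} of an edge $e$ of $H$ is $\xi(e) = \sum_f (\card{e \cap f} - 1)$, where $f$ runs over all edges that meet $e$, including $e$ itself.
\end{defn}

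\noindent Since $d_G(e) + 1 + \xi(e) = \sum_{v \in e} d_H(v) \leq rD$, an edge with large overlap has large slack.

\begin{observation}
If $k = (r-1)D + \nu$, then $s(e) \geq (r-3)D + 3\nu + 2\xi(e)$ for every edge $e$.
\end{observation}

\noindent So, once Theorem \ref{Criterion} is proved, it remains to show that a large intersecting family must have enough overlap to keep its weight down.

\section{Coloring graphs with light cliques}\label{SecColoring}
We use the partition method of Mozhan \cite{Mozhan}, with the colors grouped in pairs. Lemma \ref{Exchange} is a form of his exchange lemma; see also \cite[Lemma 2]{Rabern}. The two-step minimization, Lemmas \ref{Transfer}--\ref{Bags} and the double count leading to \eqref{LowerCount} are taken from Murff and Arsiwalla \cite[Sections 3--5]{MA}, and we include proofs. The new step is the estimate along the tree that follows \eqref{LowerCount}.

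Suppose Theorem \ref{Criterion} fails. Deleting vertices does not decrease any slack, so we may fix, for this section, a counterexample $G$ such that $G - x$ is $k$-colorable for every vertex $x$.

\begin{defn}
A \emph{state} is a proper coloring of $G - x$ with colors $1, \ldots, k$, for some vertex $x$ called the \emph{hole}. For $1 \leq i \leq \floor{k/2}$, the \emph{part} $U_i$ is the set of vertices colored $2i-1$ or $2i$. A state is \emph{minimal} if, among all states, it has the fewest vertices of even color and, subject to this, the least value of $\sum_i \card{E(G[U_i])}$. The part $U_i$ is \emph{tight} if the hole has exactly two neighbors in it. A \emph{cell} of $U_i$ is a component of $G[U_i]$ that is a path with an even number of vertices.
\end{defn}

The hole $x$ has a neighbor of every color, so at most $d(x) - k$ parts fail to be tight. Hence the number of tight parts is at least
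\begin{equation}\label{TightCount}
\frac{k-1}{2} + k - d(x) = \frac{s(x) + 1}{2}.
\end{equation}

\begin{lem}\label{Exchange}
Let $U_i$ be tight in a minimal state with hole $x$, and let $W$ be the component of $x$ in $G[U_i + x]$. Then $W$ is an odd cycle. For any $y \in W$, uncoloring $y$ and coloring $W - y$ alternately with $2i - 1$ and $2i$ gives a minimal state.
\end{lem}
\begin{proof}
Let $z$ be a neighbor of $x$ in $W$. The two neighbors of $x$ in $W$ have different colors, so we get a state by giving $x$ the color of $z$ and making $z$ the hole. No color class changes size, and the number of edges inside parts changes by $2 - d_W(z)$. Thus $d_W(z) \leq 2$ by minimality. But the new hole sees both $2i-1$ and $2i$, so $d_W(z) = 2$. Hence the new state is minimal and its $i$th part is tight, with the same component $W$. Repeating this along paths from $x$ shows that $W$ is $2$-regular. If the cycle $W$ were even, we could color it with $2i-1$ and $2i$ and obtain a $k$-coloring of $G$. So $W$ is odd. Finally, all the states described in the lemma have the same color class sizes and the same number of edges inside parts.
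\end{proof}

\noindent We call $W$ the \emph{cycle of $x$ in $U_i$}, and we call the recoloring an \emph{exchange}. It replaces the cell $W - x$ by the cell $W - y$ and leaves all other components of all parts alone.

\begin{lem}\label{Transfer}
In a minimal state, let $y$ lie in a cell of $U_i$ and let $j \neq i$. If every neighbor of $y$ in $U_j$ lies in a cell, then some cell of $U_j$ contains at least two neighbors of $y$.
\end{lem}
\begin{proof}
Suppose not. Interchanging the two colors on a cell does not change the size of any color class. By such interchanges we can give $y$ the color $2i$ and give all its neighbors in $U_j$ the color $2j$. Then recoloring $y$ with $2j - 1$ lowers the number of vertices of even color, a contradiction.
\end{proof}

Fix a minimal state $\pi$ with hole $x_0$. We will choose distinct cells $A_1, \ldots, A_n$ of $\pi$, together with vertices $x_t \in \{x_0\} \cup A_1 \cup \cdots \cup A_{t-1}$ for $1 \leq t \leq n$, such that $W_t = A_t + x_t$ induces an odd cycle. The vertices $x_t$ need not be distinct. Put
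\[R = \{x_0\} \cup A_1 \cup \cdots \cup A_n,\]
and make $R$ into a tree with root $x_0$ by declaring the vertices of $A_t$ to be children of $x_t$. (This tree need not be a subgraph of $G$.) Let $R_y$ consist of $y$ and its descendants. For $y \in R$, put $\rho_t(y) = a$ if $y \in R_a$ with $a \in A_t$, and put $\rho_t(y) = x_t$ if there is no such $a$. In particular, $\rho_t(y) = y$ for $y \in W_t$.

\begin{lem}\label{Tree}
These choices can be made, along with a minimal state $\pi_y$ with hole $y$ for each $y \in R$, so that for every $y \in R$ the following hold.
\begin{enumerate}
\item[(i)] The components of the parts of $\pi_y$ are obtained from those of $\pi$ by replacing each $A_t$ with $W_t - \rho_t(y)$, in the same part.
\item[(ii)] In each tight part of $\pi_y$, the cycle of $y$ is $(W_t - \rho_t(y)) + y$ for some $t$.
\end{enumerate}
\end{lem}
\begin{proof}
Start with $n = 0$ and $\pi_{x_0} = \pi$, so that (i) holds. Suppose (i) holds but (ii) fails for some $y$ and some cycle $W$. By (i), $W - y$ is a cell of $\pi$ different from $A_1, \ldots, A_n$, and so it is disjoint from $R$. Put $A_{n+1} = W - y$ and $x_{n+1} = y$. For each $a \in A_{n+1}$, obtain $\pi_a$ from $\pi_y$ by the exchange on $W$ that makes $a$ the hole. An old vertex $z$ has $W_{n+1} - \rho_{n+1}(z) = A_{n+1}$. A new vertex $a$ has $\rho_{n+1}(a) = a$, and $\rho_t(a) = \rho_t(y)$ for $t \leq n$. Thus (i) still holds. Since $R$ grows at each step, the process ends.
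\end{proof}

Let $L_t$ be the set of $y \in R$ such that $(W_t - \rho_t(y)) + y$ is the cycle of $y$ in a tight part of $\pi_y$. By \eqref{TightCount} and (ii), each $y \in R$ lies in at least $(s(y) + 1)/2$ of the sets $L_t$. We split $L_t$ into the \emph{bags}
\[B_t(a) = \{y \in L_t \mid \rho_t(y) = a\}, \qquad a \in W_t.\]

\begin{lem}\label{Bags}
If $a$ and $a'$ are adjacent on $W_t$, then $B_t(a) \cup B_t(a')$ is a clique.
\end{lem}
\begin{proof}
Write $W$, $L$ and $\rho$ for $W_t$, $L_t$ and $\rho_t$, and let $j$ be the index of the part containing $A_t$.

\begin{claim}
Let $y \in L - W$ and $z \in R - y$. Then $y$ has at least two neighbors in $W - \rho(z)$. If also $z \in L$ and $u \in W - \rho(z)$, then $y$ has at least two neighbors in $(W - \rho(z) - u) + z$.
\end{claim}

The cells $W_\ell - \rho_\ell(z)$ of $\pi_z$, for $1 \leq \ell \leq n$, are disjoint subsets of $R - z$ with total size $\card{R} - 1$. So one of them contains $y$. This cell is not in part $j$, because $y$ lies outside the component $W - \rho(z)$ while at least one of its two neighbors in $W - \rho(y)$ lies inside.

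Now compare part $j$ in $\pi_z$ and in $\pi_y$. In $\pi_y$, all neighbors of $y$ in this part lie in $W - \rho(y)$. Hence $y$ has no neighbor in any component of part $j$ that is not replaced in (i). Also, if $\ell \neq t$ and $A_\ell$ is in part $j$, then the only possible neighbor of $y$ in $W_\ell - \rho_\ell(z)$ is $\rho_\ell(y)$. So Lemma \ref{Transfer} applies to $y$ in $\pi_z$, and the cell it provides must be $W - \rho(z)$. For the second assertion, first make $u$ the hole by an exchange on the cycle of $z$. This replaces $W - \rho(z)$ by $(W - \rho(z) - u) + z$ and changes no other component, so the same argument applies. The claim is proved.

Let $y \in L - W$. Its neighbors on the path $W - \rho(y)$ are exactly the two ends. Applying the claim with $z$ equal to one of these ends shows that $y$ is also adjacent to $\rho(y)$. Thus the neighbors of $y$ in $W$ are $\rho(y)$ and the two vertices next to it on $W$.

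Finally, take distinct $y, z \in L$ with $\rho(y)$ and $\rho(z)$ equal or adjacent. If both lie in $W$, they are adjacent. If just one does, they are adjacent by the previous paragraph. If neither does, then $y$ has exactly two neighbors in $W - \rho(z)$. Taking $u$ to be one of them in the claim shows that $y$ is adjacent to $z$.
\end{proof}

A long odd cycle $W_t$ can have $2p(L_t) > \card{A_t}$, and this is why such cycles appear in the criterion of \cite{MA}. But it can happen only when the subtrees hanging from $A_t$ are heavy, and we can charge the difference to them.

\begin{proof}[Proof of Theorem \ref{Criterion}]
Put $\epsilon_t = 2p(L_t) - \card{A_t}$. Each $y \in R$ contributes at least $(s(y) + 1)p(y) = 1 + p(y)$ to $\sum_t 2p(L_t)$. As $\card{R} = 1 + \sum_t \card{A_t}$, we get
\begin{equation}\label{LowerCount}
\sum_t \epsilon_t \geq 1 + p(R).
\end{equation}

For $y \in R$ put $g(y) = \min\{1, p(R_y)\}$, and put $g_t = \sum_{a \in A_t} g(a)$. We show that
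\begin{equation}\label{Excess}
\epsilon_t \leq g_t - \min\{1, g_t\}.
\end{equation}
If $W_t$ is a triangle, then $L_t$ is a clique by Lemma \ref{Bags}, so $\epsilon_t \leq 0$ and \eqref{Excess} holds. Otherwise $W_t$ has odd length $h \geq 5$. Let $P_0, \ldots, P_{h-1}$ be the weights of its bags in cyclic order, starting with $B_t(x_t)$, and put $Q = P_1 + \cdots + P_{h-1}$. By Lemma \ref{Bags},
\[2P_0 + Q = (P_0 + P_1) + (P_2 + P_3) + \cdots + (P_{h-1} + P_0) \leq \frac{h+1}{2} \leq h - 2.\]
Hence $\epsilon_t = 2P_0 + 2Q - (h-1) \leq Q - 1$. For $a \in A_t$, the bag $B_t(a)$ is a clique contained in $R_a$, so its weight is at most $g(a)$. Thus $Q \leq g_t$, and \eqref{Excess} follows.

Since the function $\min\{1, \cdot\}$ is nondecreasing and subadditive on $[0, \infty)$, every $y \in R$ satisfies
\[g(y) \leq p(y) + \sum_{t \geq 1 \,:\, x_t = y} \min\{1, g_t\}.\]
Summing over $y$ gives $g(x_0) + \sum_t g_t \leq p(R) + \sum_t \min\{1, g_t\}$. Together with \eqref{Excess}, this yields $\sum_t \epsilon_t \leq p(R)$, contradicting \eqref{LowerCount}.
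\end{proof}

\section{Proving the bounds}\label{SecBounds}
Let $H$ be as in the Main Theorem, and let $K$ be a nonempty family of pairwise intersecting edges of $H$. Fix numbers $z_e > 0$, for $e \in K$, with sum $1$. In this section all sums over edges run over $K$. Put
\[S = \sum_e z_e^2, \qquad N = \sum_{e, f} (\card{e \cap f} - 1) z_e z_f, \qquad y_v = \sum_{e \ni v} z_e.\]
The sum defining $N$ is over ordered pairs and includes $e = f$, so $N > 0$. Our goal is
\begin{equation}\label{Goal}
(r-3)DS + 3\nu S + 2N \geq 1,
\end{equation}
with $\nu = 0$ when $H$ is $r$-partite and with $\nu = \mu$ in general. The quantity $1 + N$ is the average size of the intersection of two edges of $K$; averages of this kind were studied by F\"uredi, Kahn and Seymour \cite{FKS}.

By Cauchy--Schwarz, $y_v^2 \leq D\sum_{e \ni v} z_e^2$. Therefore
\begin{equation}\label{Degrees}
1 + N = \sum_v y_v^2 \leq rDS.
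\end{equation}
Write $\one_X \in \mathbb{R}^{V(H)}$ for the indicator vector of $X$. For each vertex $v$, put
\[a_v = \sum_{e \ni v} z_e \one_{e - v}, \qquad c_v = \sum_{e \not\ni v} z_e \one_e.\]
The vector $a_v + c_v$ has entry $0$ at $v$ and entry $y_u$ at each $u \neq v$. From this and the fact that $K$ is intersecting, we get
\begin{equation}\label{Split}
1 + N = y_v^2 + \norm{a_v + c_v}^2, \qquad \ip{a_v}{c_v} \geq y_v(1 - y_v).
\end{equation}

\begin{lem}\label{Vectors}
If $\ip{a}{c} \geq \gamma \geq 0$, then $\norm{a + c}^2 \geq 4\gamma$. If also $\norm{a} < \beta \leq \sqrt{\gamma}$, then $\norm{a + c} > \beta + \gamma/\beta$.
\end{lem}
\begin{proof}
The first assertion follows from $\norm{a + c}^2 = \norm{a - c}^2 + 4\ip{a}{c}$. In the second we have $\gamma > 0$, so $a \neq 0$. Projecting onto $a$ gives $\norm{a + c} \geq \norm{a} + \gamma/\norm{a}$, and $x + \gamma/x$ is strictly decreasing on $(0, \sqrt{\gamma}]$.
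\end{proof}

We begin with families that are close to a star. Put $y = \max_v y_v$.

\begin{lem}\label{Heavy}
We have
\begin{equation}\label{StarBound}
DS \geq y^2 + \frac{(1-y)^2}{r-1}.
\end{equation}
If $r = 4$ and $y \geq \frac47$, or if $r \geq 5$ and $y \geq \frac12$, then \eqref{Goal} holds with $\nu = 0$.
\end{lem}
\begin{proof}
Choose $v$ with $y_v = y$ and an edge $e \in K$ containing $v$. At most $D$ edges of $K$ contain $v$. The rest all meet $e - v$, so there are at most $(r-1)D$ of them. Applying Cauchy--Schwarz to these two groups of edges gives \eqref{StarBound}.

By \eqref{Split} and Lemma \ref{Vectors}, $N \geq y^2 + 4y(1-y) - 1 = (1-y)(3y-1)$. So for $r = 4$,
\[DS + 2N - 1 \geq y^2 + \tfrac13(1-y)^2 + 2(1-y)(3y-1) - 1 = \tfrac23(1-y)(7y-4),\]
while for $r \geq 5$,
\[(r-3)DS + 2N - 1 \geq 2y^2 + 2(1-y)(3y-1) - 1 = (2y-1)(3-2y).\]
In each case the right side is nonnegative in the stated range, since $y \leq 1$.
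\end{proof}

\begin{lem}\label{Partite}
If $H$ is $r$-partite, then \eqref{Goal} holds with $\nu = 0$.
\end{lem}
\begin{proof}
Put $\eta = \max\{0, 2y - 1\}$. By Lemma \ref{Heavy} we may assume that either $\eta = 0$, or else $r = 4$ and $0 < \eta < \frac17$. Fix a side $X$. We have $\sum_{v \in X} y_v = 1$. Edges through distinct $v, w \in X$ must meet outside $X$, so $\ip{a_v}{a_w} \geq y_v y_w$. We claim that
\begin{equation}\label{Side}
\Bigl\Vert \sum_{v \in X} a_v \Bigr\Vert^2 \geq 1 - \eta^2.
\end{equation}
If $\norm{a_v} \geq y_v$ for all $v \in X$, then expanding shows that the left side is at least $1$. Otherwise choose $v \in X$ with $\norm{a_v} < y_v$, and apply Lemma \ref{Vectors} with $a = a_v$, $c = \sum_{w \in X - v} a_w$ and $\gamma = y_v(1 - y_v)$. If $y_v \leq \frac12$, we may take $\beta = y_v$, and we get $\norm{a + c} > 1$. If $y_v > \frac12$, we get $\norm{a + c}^2 \geq 1 - (2y_v - 1)^2 \geq 1 - \eta^2$. This proves \eqref{Side}.

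The left side of \eqref{Side} equals $\sum_{u \notin X} y_u^2$, so $\sum_{v \in X} y_v^2 \leq N + \eta^2$ by \eqref{Degrees}. Summing over the $r$ sides gives $1 + N \leq r(N + \eta^2)$, that is,
\[N \geq \frac{1 - r\eta^2}{r-1}.\]
If $\eta = 0$, then $N \geq \frac{1}{r-1}$, hence $DS \geq \frac{1}{r-1}$ by \eqref{Degrees}, and \eqref{Goal} follows. Otherwise $r = 4$ and $y = \frac{1 + \eta}{2}$, so \eqref{StarBound} gives
\[DS + 2N \geq \frac{1 + \eta + \eta^2}{3} + \frac{2 - 8\eta^2}{3} = 1 + \frac{\eta(1 - 7\eta)}{3} \geq 1. \qedhere\]
\end{proof}

\begin{lem}\label{General}
For every $H$, inequality \eqref{Goal} holds with $\nu = \mu$.
\end{lem}
\begin{proof}
Put $\theta = \frac{r-1}{r}$. The number $\frac{1}{1 + \theta} = \frac{r}{2r-1}$ exceeds $\frac12$, and equals $\frac47$ when $r = 4$. So by Lemma \ref{Heavy} we may assume that $y < \frac{1}{1 + \theta}$. Let
\[T = \sum_v \norm{a_v}^2 = \sum_v \sum_{u \neq v} \Bigl(\sum_{e \ni u, v} z_e\Bigr)^2 = \sum_{e, f} \card{e \cap f}(\card{e \cap f} - 1) z_e z_f.\]
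The last expression shows that $T \leq rN$. Cauchy--Schwarz applied to the one before it shows that $T \leq r(r-1)\mu S$. Using this and \eqref{Degrees},
\[(r-3)DS + 3\mu S + 2N \geq 1 + \frac{3}{r(r-1)}\left(T + (r-1)^2 N - (r-1)\right).\]
It therefore suffices to prove that
\begin{equation}\label{Reduced}
T + (r-1)^2 N \geq r - 1.
\end{equation}
This is clear if $N \geq \frac13$. So assume $N < \frac13$, and define $\tau \in (\frac12, 1)$ by
\[1 + N = \frac{1}{1 - \tau + \tau^2}, \qquad \text{so that} \qquad N = \tau(1 - \tau)(1 + N).\]

Put $\sigma = \min\{\tau, \theta\}$. We claim that $\norm{a_v}^2 \geq \sigma y_v^2$ for every $v$. Suppose this fails for $v$. Since $y_v < \frac{1}{1 + \sigma}$, we have $\sigma y_v^2 \leq y_v(1 - y_v)$. So we may apply Lemma \ref{Vectors} to \eqref{Split} with $\gamma = y_v(1 - y_v)$ and $\beta = \sqrt{\sigma}\, y_v$. This gives
\[1 + N > y_v^2 + \frac{(1 - (1 - \sigma)y_v)^2}{\sigma} \geq \frac{1}{(1 - \sigma)^2 + \sigma} \geq \frac{1}{1 - \tau + \tau^2},\]
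where the second inequality is Cauchy--Schwarz and the third holds because $\frac12 \leq \sigma \leq \tau$. This contradicts the definition of $\tau$ and proves the claim. Summing over $v$ gives $T \geq \sigma(1 + N)$.

If $\tau > \theta$, then
\[T \leq rN = r\tau(1 - \tau)(1 + N) < r\theta(1 - \theta)(1 + N) = \sigma(1 + N),\]
which is impossible. Hence $\sigma = \tau \leq \theta$, and
\begin{align*}
\frac{T + (r-1)^2 N - (r-1)}{1 + N} &\geq \tau + (r-1)^2\tau(1 - \tau) - (r-1)(1 - \tau + \tau^2) \\
&= (r - 1 - r\tau)\bigl((r-1)\tau - 1\bigr).
\end{align*}
Both factors are nonnegative, as $\frac12 < \tau \leq \theta$. This proves \eqref{Reduced}.
\end{proof}

\noindent It remains only to choose the numbers $z_e$.

\begin{proof}[Proof of Main Theorem]
We may assume $H$ has an edge. Put $\nu = 0$ for (a) and $\nu = \mu$ for (b). Let $k = (r-1)D + \nu$ and let $G$ be the line graph of $H$. By the Observation, all slacks in $G$ are positive. Let $K$ be a nonempty clique of $G$, and put $z_e = p(e)/p(K)$ for $e \in K$. From $z_e z_f \leq \frac12(z_e^2 + z_f^2)$ we get $N \leq \sum_e \xi(e) z_e^2$. Hence the Observation, together with Lemma \ref{Partite} or Lemma \ref{General}, gives
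\[\frac{1}{p(K)} = \sum_e s(e) z_e^2 \geq (r-3)DS + 3\nu S + 2N \geq 1.\]
So every clique has weight at most $1$, and $\chi'(H) = \chi(G) \leq k$ by Theorem \ref{Criterion}.
\end{proof}

\section{The standard constructions}\label{SecConstructions}
Suppose $r - 1$ is a prime power, and take a projective plane of order $r - 1$. Repeat each line $\mu$ times. The result is $r$-uniform, with degree $D = r\mu$ and codegree $\mu$. It has $(r^2 - r + 1)\mu = (r-1)D + \mu$ edges, any two of which meet. So equality holds in (b).

Next, start from the same plane and delete a point together with the $r$ lines through it. The remaining points of these $r$ lines are the sides of an $r$-partite hypergraph whose edges are the other $(r-1)^2$ lines. Repeating each edge $m$ times gives degree $D = (r-1)m$ and $(r-1)D$ pairwise intersecting edges. So equality holds in (a).

Both constructions also work for $r = 3$, but our proof does not. In a $D$-regular linear $3$-uniform hypergraph, every edge has slack $4$ when $k = 2D$ and slack $7$ when $k = 2D + 1$. Thus, once $D \geq 8$, the edges through a single vertex form a clique too heavy for Theorem \ref{Criterion}. We leave open whether the Main Theorem holds for $r = 3$.

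\begin{thebibliography}{99}
\bibitem{Berge}
C. Berge.
\newblock On the chromatic index of a linear hypergraph and the Chv\'atal conjecture.
\newblock {\em Ann. New York Acad. Sci.,} \textbf{555}, 1989, 40--44.

\bibitem{ChanLau}
Y.H. Chan, L.C. Lau.
\newblock On linear and semidefinite programming relaxations for hypergraph matching.
\newblock {\em Math. Program.,} \textbf{135}, 2012, 123--148.

\bibitem{FurediMatching}
Z. F\"uredi.
\newblock Maximum degree and fractional matchings in uniform hypergraphs.
\newblock {\em Combinatorica,} \textbf{1}, 1981, 155--162.

\bibitem{FurediIndex}
Z. F\"uredi.
\newblock The chromatic index of simple hypergraphs.
\newblock {\em Graphs Combin.,} \textbf{2}, 1986, 89--92.

\bibitem{FKS}
Z. F\"uredi, J. Kahn, P.D. Seymour.
\newblock On the fractional matching polytope of a hypergraph.
\newblock {\em Combinatorica,} \textbf{13}, 1993, 167--180.

\bibitem{KKKMO}
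D.Y. Kang, T. Kelly, D. K\"uhn, A. Methuku, D. Osthus.
\newblock Solution to a problem of Erd\H{o}s on the chromatic index of hypergraphs with bounded codegree.
\newblock {\em Proc. London Math. Soc.,} \textbf{129}, 2024.

\bibitem{Konig}
D. K\H{o}nig.
\newblock \"Uber Graphen und ihre Anwendung auf Determinantentheorie und Mengenlehre.
\newblock {\em Math. Ann.,} \textbf{77}, 1916, 453--465.

\bibitem{Mozhan}
N.N. Mozhan.
\newblock Chromatic number of graphs with a density that does not exceed two-thirds of the maximal degree.
\newblock {\em Metody Diskretn. Anal.,} \textbf{39}, 1983, 52--65.

\bibitem{MA}
T. Murff, X.D. Arsiwalla.
\newblock Palette orders, a local Reed-type inequality, and the Berge--F\"uredi bound.
\newblock arXiv:2612.39835.

\bibitem{PS}
N. Pippenger, J. Spencer.
\newblock Asymptotic behavior of the chromatic index for hypergraphs.
\newblock {\em J. Combin. Theory Ser. A,} \textbf{51}, 1989, 24--42.

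\bibitem{Rabern}
L. Rabern.
\newblock An improvement on Brooks' Theorem.
\newblock arXiv preprint, 2011.

\bibitem{Vizing}
V.G. Vizing.
\newblock On an estimate of the chromatic class of a $p$-graph.
\newblock {\em Diskret. Analiz,} \textbf{3}, 1964, 25--30.
\end{thebibliography}
\end{document}
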